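\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\Cone{{\mathcal C}}
\def\Ball{{\mathfrak B}}
\def\g{{\mathfrak g}}
\def\interior{\operatorname{int}}
\def\Gr{\operatorname{Gr}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\Sp{\operatorname{Sp}}
\def\Spin{\operatorname{Spin}}
\def\ad{\operatorname{ad}}

\title{Benz\'ecri charts and rigidity of domains in flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a domain in the Grassmannian of $p$--planes in $\RR^{p+q}$, with $p,q\ge2$, which is bounded in an affine chart and has cocompact projective automorphism group, is the symmetric space of $\SO(p,q)$. We obtain the analogous classification in every flag manifold of a split simple real Lie group, other than projective space. For these groups this answers a question of van Limbeek and Zimmer.
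\end{abstract}

\maketitle

A {\em flag manifold} is a quotient $X=G/P$ of a connected, non-compact, simple real Lie group by a proper parabolic subgroup. An {\em affine chart} is a translate of the open Schubert cell. A {\em domain} is a non-empty connected open subset of $X$, and it is {\em proper} if its closure lies in an affine chart. It is {\em quasi-homogeneous} if its stabilizer in $G$ acts cocompactly on it, and {\em divisible} if some discrete subgroup does.

Real projective space contains many proper divisible domains that are not homogeneous \cite{Be,BV}. One source is the theorem of Koszul \cite{Ko} that such domains survive a small deformation of the group. Quasi-Fuchsian groups give further examples in conformal spheres. There are also symmetric examples. If the unipotent radical of $P$ is abelian then $X$ is called a {\em Nagano space}. It is a compact symmetric space, and its non-compact dual embeds in it as a proper divisible domain, the {\em standard domain} \cite{Na}.

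Van Limbeek and Zimmer \cite{LZ} raised the question of whether divisible domains in the other flag manifolds must be symmetric. They proved this for convex domains in $\Gr_p(\RR^{2p})$. We prove it for all the Grassmannians, with no assumption of convexity or discreteness.

\begin{theorem}\label{grass}
Suppose $p,q\ge2$ and $\Omega$ is a proper quasi-homogeneous domain in $\Gr_p(\RR^{p+q})$. Then there is a quadratic form of signature $(p,q)$ such that $\Omega$ is the set of $p$--planes on which this form is positive definite.
\end{theorem}

Zimmer \cite{Z} showed that if $P$ is not maximal then $X$ contains no proper quasi-homogeneous domain. A maximal parabolic is determined by one simple restricted root $\alpha$. We say $X$ has {\em real type} if the root space of $\alpha$ has dimension one. This is automatic when $G$ is split. In section \ref{charts} we embed $X$ in a projective space, and {\em projective equivalence} refers to this embedding.

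\begin{theorem}\label{main}
Suppose $X$ has real type and is not a real projective space, and $\Omega\subset X$ is a proper quasi-homogeneous domain. Then $X$ is one of the Nagano spaces listed in section \ref{nagano}, and $\Omega$ is projectively equivalent to the standard domain.
\end{theorem}

\begin{corollary}\label{split}
Suppose $G$ is split and $X$ is any flag manifold of $G$ other than a real projective space. Then every proper quasi-homogeneous domain in $X$ is a standard domain.
\end{corollary}

\begin{corollary}\label{closed}
Suppose $X$ is as in (\ref{main}) and $M$ is a closed connected $(G,X)$--manifold whose developing map has proper image. Then the developing map is a diffeomorphism onto a standard domain.
\end{corollary}

One step of the proof applies to every simple group. It rules out most flag manifolds.

\begin{theorem}\label{obstruction}
Suppose $P$ is the maximal parabolic determined by $\alpha$, and $X$ contains a proper quasi-homogeneous domain. Then either $X$ is a Nagano space, or else the restricted root system and $\alpha$ are one of $(B_n,\alpha_n)$, $(C_n,\alpha_1)$, $(BC_n,\alpha_1)$, $(BC_n,\alpha_n)$.
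\end{theorem}

The method has parallels with the extension of Koszul's theorem by Cooper, Long and Tillmann \cite{CLT}. They work on the tautological line bundle, where a convex structure is recorded by a {\em convexity function} with positive Hessian. Each convex piece of a manifold has a characteristic convexity function. Benz\'ecri's charts control these functions uniformly, and this allows them to be patched together. Like them we use Benz\'ecri charts, and we borrow their language of convexity functions, with pieces that are slices of $\Omega$.

The Grassmannian shows how this goes. Think of $\Omega$ as a bounded set of $p\times q$ matrices. Cocompactness means that each point of $\Omega$ can be moved to the origin by an element of $G$ so that $\Omega$ lies between two fixed balls. We call such an element a Benz\'ecri chart. Now intersect $\Omega$ with a translate of a $2\times2$ block. This slice may have no automorphisms at all, but it still has Benz\'ecri charts. It lies in $\Gr_2(\RR^4)$, which is a quadric in $\RR P^5$. The charts force the convex hull of the slice in the tautological cone to be a sum of two Lorentz cones.

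Thus the characteristic convexity function of each slice is $-\frac12\log$ of a polynomial. Any two rank-one directions lie in a common block, and it follows that these polynomials fit together to give a single polynomial $B$. The Hessian of $-\frac12\log B$ at one point supplies the quadratic form in (\ref{grass}). For the standard domain $B(Z)=\det(1-ZZ^t)$. In \cite{CLT} the functions only nearly agree and are blended with a cut-off. Here they agree up to constants, and this is the source of rigidity.

Section \ref{charts} introduces Benz\'ecri charts. The group acting on $\Omega$ is used only to produce them, so what we really classify in (\ref{uniformmain}) are the domains that have such charts. Section \ref{slices} defines slices and proves (\ref{obstruction}). Section \ref{quadrics} treats quadrics, and section \ref{nagano} collects standard facts about Nagano spaces. The convexity functions are patched in section \ref{patching}, where the remaining results are proved. A proposition in linear algebra is postponed to section \ref{hessians}. For (\ref{grass}) one may skip (\ref{weights}) and read section \ref{nagano} with matrices in mind.

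Besides \cite{LZ} and \cite{Z}, the closest earlier results are those of Galiay \cite{G1} for Shilov boundaries of tube domains, and of Chalumeau and Galiay \cite{CG} for quadrics, including $\Gr_2(\RR^4)$. Both prove rigidity in these spaces under a hypothesis on the automorphism group that is weaker than cocompactness. Since our slices have no group, we must prove the quadric case again. Claims 1 and 2 in (\ref{quadricthm}) adapt arguments from \cite{LZ} and \cite{CG}. Dual domains and projective embeddings were brought to this problem in \cite{Z}, and photons in Nagano spaces of real type are studied by Galiay in \cite{G2}. Having Benz\'ecri charts is an analog of the uniform squeezing property in complex analysis \cite{Y}.

We do not classify domains in the flag manifolds allowed by (\ref{obstruction}) that are not of real type, for example the quaternionic Grassmannians. For complex groups there are K\"ahler--Einstein methods, see Kobayashi and Ochiai \cite{KO}.

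\section{Benz\'ecri Charts}\label{charts}

In this section $P$ is any maximal parabolic. Fix a Cartan involution $\theta$ with maximal compact subgroup $K$, a maximal split subspace $\mathfrak a$, and a system of simple restricted roots, so that $P$ is the standard parabolic determined by $\alpha$.

By Tits \cite{Ti} a finite cover of $G$ has an irreducible real representation $V$ whose highest restricted weight space is a line with stabilizer $P$. We replace $G$ by the image of this cover in $\SL(V)$. The highest weight $\omega$ is orthogonal to all the simple roots except $\alpha$. If $X$ has real type then we can, and do, choose $V$ with $\langle\omega,\alpha^\vee\rangle=1$. For the Grassmannian $V=\Lambda^p\RR^{p+q}$. Give $V$ a $K$--invariant Euclidean norm for which $\mathfrak a$ acts by symmetric matrices.

Let $o$ be a unit highest weight vector, and let $o^*\in V^*$ be $1$ on $o$ and zero on the other weight spaces. Then
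$$X=G\cdot[o]\subset\PP(V)\qquad\text{and}\qquad X^*=G\cdot[o^*]\subset\PP(V^*).$$
The cone over $X$ in $V\setminus0$ is the {\em tautological bundle}. We often use one symbol for a vector and its projective class. The affine charts are the sets $X\setminus\ker\xi$ with $\xi\in X^*$, and $G$ is transitive on the pairs $(x,\xi)$ with $\xi(x)\ne0$. Every non-empty open subset of $X$ spans $V$, and similarly for $X^*$.

The {\em dual} of an open set $A\subset X$ is
$$A^*=\{\xi\in X^*\ :\ \xi(y)\ne0\text{ for all }y\in A\}.$$
It is compact. Indeed if $\xi$ vanishes at $y\in A$, then each nearby functional is $g\xi$ with $g$ near the identity, and this vanishes at $gy\in A$. The dual of an open subset of $X^*$ is defined in the same way, and is a compact subset of $X$.

\begin{definition}
Suppose $U\subset X$ and $W\subset X^*$ are open neighborhoods of $o$ and $o^*$. A {\em Benz\'ecri chart} of size $(U,W)$ for a domain $\Omega$ at $x$ is an element $g\in G$ with
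$$g[o]=x,\qquad gU\subset\Omega,\qquad gW\subset\Omega^*.$$
The domain is {\em uniform} if it has Benz\'ecri charts of one size at all its points.
\end{definition}

From now on {\em chart}, without the word {\em affine}, means a Benz\'ecri chart of this size. After shrinking, we assume $U$ and $W$ are connected and invariant under $K\cap P$. The theorem of Benz\'ecri \cite{Bz}, see also \cite[\S9]{CLT}, says that every properly convex domain in real projective space is uniform.

Suppose $G'\subset\SL_\pm(V)$ preserves $X$ and $X^*$ and contains $G$ with finite index. Coset representatives can be chosen to fix $[o]$ and $[o^*]$. Hence a domain that has charts of one size in $G'$ has charts of one smaller size in $G$.

\begin{lemma}\label{qhuniform}
A proper quasi-homogeneous domain is uniform.
\end{lemma}
\begin{proof}
Since $\Omega$ is proper, $\Omega^*$ has an interior point $\xi$. Let $L\subset\Omega$ be a compact set whose translates under the stabilizer of $\Omega$ cover $\Omega$. There is a compact $F\subset G$ with $F\cdot([o],[o^*])=L\times\{\xi\}$. If $U$ and $W$ are small then every $f\in F$ is a chart. So is $\gamma f$ whenever $\gamma$ preserves $\Omega$.
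\end{proof}

The next result says that a change of chart stretches the base point about as much as it stretches anything.

\begin{lemma}[change of chart]\label{harnack}
There is $\kappa$, depending only on $(U,W)$, with the following property. Suppose $g$ and $h$ are charts for the same domain and $f=g^{-1}h$. Then
$$\|f\|\le\kappa\,|fo|\qquad\text{and}\qquad\|f\|\le\kappa\,|o^*\circ f|.$$
\end{lemma}
\begin{proof}
The set $U^*$ is compact and no member of it vanishes at $o$. Hence there is $\kappa_1$ with $|\eta|\le\kappa_1|\eta(o)|$ for all $\eta\in U^*$. If $\xi\in W$ then $\xi$ has no zero on $fU$, so $\xi\circ f\in U^*$ and
$$|\xi\circ f|\le\kappa_1|\xi(fo)|\le\kappa_1|\xi|\,|fo|.$$
Letting $\xi$ run through a basis of $V^*$ contained in $W$ gives the first inequality. For the second, use $fU\subset W^*$ and a basis of $V$ contained in $U$.
\end{proof}

\section{Slices}\label{slices}

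Suppose $J$ is a connected set of simple roots that contains $\alpha$. Let $G_J$ be the connected subgroup generated by the root spaces of the roots in the span of $J$. Set $X_J=G_J\cdot[o]$ and let $V_J\subset V$ be its span. Then $V_J$ is the sum of the weight spaces whose weights differ from $\omega$ by a combination of $J$, and $X_J=X\cap\PP(V_J)$. The stabilizer $Q_J$ of $X_J$ is a standard parabolic, and its unipotent radical acts trivially on $V_J$.

A {\em slice of type $J$} is a $G$--translate of $X_J$. The point of this definition is that the slices through a given point form a compact family.

\begin{lemma}\label{slicechart}
Suppose $\Omega$ is uniform and $Y$ is a slice of type $J$ through $x\in\Omega$. Then there is a chart $g$ at $x$ with $gX_J=Y$.
\end{lemma}
\begin{proof}
Let $h$ be a chart at $x$. The slice $h^{-1}Y$ contains $[o]$, and $G_J$ is transitive on $X_J$, so $h^{-1}Y$ is a $P$--translate of $X_J$. The Iwasawa decomposition gives $P=(K\cap P)(P\cap Q_J)$. Hence $h^{-1}Y=kX_J$ with $k\in K\cap P$. Take $g=hk$.
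\end{proof}

\begin{proposition}\label{weights}
Suppose $X$ contains a uniform domain. Then the coefficient of $\alpha$ is at most one in every restricted root that has the same length as $\alpha$.
\end{proposition}
\begin{proof}
Take $J=\{\alpha\}$ and set $N=\langle\omega,\alpha^\vee\rangle$. We may assume the identity is a chart for the uniform domain $\Omega$. The connected set $X_J$ meets $\Omega$, and it also meets $\ker o^*$, which is disjoint from $\Omega$. So there are points $x_i\in\Omega\cap X_J$ that converge to a point $x\notin\Omega$. By (\ref{slicechart}) there is a chart $g_i\in Q_J$ at $x_i$.

Let $m_i$ be the Levi component of $g_i$. The Cartan decomposition of the Levi subgroup gives $m_i=k_i\exp(a_i)k_i'$, where $a_i\in\mathfrak a$ and $k_i,k_i'\in K\cap Q_J$. Set $t_i=|\alpha(a_i)|$. The weights of $V_J$ run from $\omega$ to $\omega-N\alpha$, so
$$\|g_i|V_J\|\cdot\|g_i^{-1}|V_J\|=e^{Nt_i}.$$
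It follows that $t_i\to\infty$. Otherwise a subsequence of $g_i|V_J$ converges in the projective group of $V_J$, and then $x\in g_i(U\cap X_J)\subset\Omega$ for large $i$. By (\ref{harnack})
$$\|g_i\|\,\|g_i^{-1}\|\le\kappa^2|g_io|\,|g_i^{-1}o|\le\kappa^2e^{Nt_i}.$$

Suppose $\gamma$ is a positive root of the same length as $\alpha$, in which $\alpha$ has coefficient $n$. Then $\langle\omega,\gamma^\vee\rangle=nN$. The Weyl group carries $\gamma$ to $\alpha$, so $V$ has a weight $\lambda$ with $\langle\lambda,\alpha^\vee\rangle=nN$. Thus $\lambda-nN\alpha$ is also a weight. Now $g_i$ is block triangular for an orthogonal splitting of $V$, and $m_i$ is its block diagonal part. Hence
$$\|g_i\|\,\|g_i^{-1}\|\ge\|m_i\|\,\|m_i^{-1}\|\ge e^{nNt_i}.$$
Therefore $n\le1$.
\end{proof}

\begin{proof}[Proof of (\ref{obstruction})]
Apply (\ref{qhuniform}) and (\ref{weights}). If the root system is reduced and $\alpha$ is long, then $\alpha$ has coefficient one in the highest root, so the unipotent radical of $P$ is abelian. If it is reduced and $\alpha$ is short, then $\alpha$ has coefficient one in the highest short root. This happens only for $(B_n,\alpha_n)$ and $(C_n,\alpha_1)$. In $BC_n$, the root $e_1+e_2$ excludes $\alpha_i$ for $1<i<n$.
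\end{proof}

A slice of type $J$ is a {\em quadric slice} if $G_J$ acts on $V_J$ as the identity component of an orthogonal group in its standard representation, so that $X_J$ is the set of null lines.

\begin{lemma}[slices inherit charts]\label{inherit}
Suppose $\Omega$ is uniform and $Y$ is a quadric slice. Then each component $D$ of $\Omega\cap Y$ is a uniform domain in $Y$.
\end{lemma}
\begin{proof}
We may assume $Y=X_J$. Restriction to $V_J$ identifies $G_J\cdot[o^*]$ with the dual quadric $X_J^*$. Let $U_J$ and $W_J$ be the components of $U\cap X_J$ and $W\cap X_J^*$ that contain the base points. Given $x\in D$, choose a chart $g\in Q_J$ at $x$ by (\ref{slicechart}), and set $\bar g=g|V_J$. Then $\bar gU_J\subset D$. If $\xi\in W_J$ then $\bar g(\xi|V_J)=(g\xi)|V_J$ has no zero on $D$. Thus $\bar g$, after rescaling, is a chart of size $(U_J,W_J)$ in the group of the quadric. This group contains $G_J|V_J$ with finite index.
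\end{proof}

\section{Quadrics and Diamonds}\label{quadrics}

In this section $V$ has a form $\langle\cdot,\cdot\rangle$ of signature $(a+1,b+1)$, where $a,b\ge1$ and $a+b\ge3$, and $X$ is the set of null lines. We show that there is only one uniform domain in $X$ up to projective equivalence.

The form identifies $X^*$ with $X$, and we write $o^*=\langle o',\cdot\rangle$. If $x$ and $x'$ are null vectors with $\langle x,x'\rangle=1$, then the affine chart $X\setminus x'^\perp$ is parameterized by
\begin{equation}\label{affinechart}
\tilde v=x+v-\tfrac12\langle v,v\rangle x',\qquad v\in\{x,x'\}^\perp .
\end{equation}
A {\em photon} is a projective line in $X$. In an affine chart the photons are the null lines. Null vectors span, so any two points of a domain are joined by a finite chain of photon segments in that domain. The {\em star} of a domain $\Omega$ at $x$ is the union, over all photons $\ell$ through $x$, of the component of $\ell\cap\Omega$ that contains $x$.

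\begin{definition}
Suppose $V=V_+\oplus V_-$ is an orthogonal splitting with signatures $(a,1)$ and $(1,b)$. Let $C_+$ be the closure of a component of the negative vectors in $V_+$, and $C_-$ the closure of a component of the positive vectors in $V_-$. The set $D=X\cap\PP(\interior(C_+\oplus C_-))$ is called a {\em diamond}.
\end{definition}

Let $\sigma$ be the involution that is $\pm1$ on $V_\pm$, and set $\beta(x)=-\langle x,\sigma x\rangle$. Then $D$ is a component of $X\cap\{\beta>0\}$. The characteristic function of the cone $C_+\oplus C_-$ is a constant times
$$|\langle x_+,x_+\rangle|^{-(a+1)/2}\,|\langle x_-,x_-\rangle|^{-(b+1)/2}.$$
On the null cone both inner products have absolute value $\beta/2$. So on the tautological bundle over $D$ the characteristic convexity function of \cite[\S4]{CLT} is $-\frac12\log\beta$ plus a constant.

\begin{lemma}\label{diamond}
Suppose $D$ is a diamond and $x\in D$. In an affine chart (\ref{affinechart}) set $B(v)=\beta(\tilde v)/\beta(x)$.
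\begin{itemize}
\item[(1)] Each photon through $x$ meets $D$ in an interval whose two endpoints are the zeros of $\beta$ on that photon.
\item[(2)] If $dB(0)=0$ then $\sigma$ preserves $\{x,x'\}^\perp$ and
$$B(v)=1-q(v,\sigma v)+\tfrac14q(v,v)^2,\qquad q=\langle\cdot,\cdot\rangle/\beta(x).$$
The form $q(\cdot,\sigma\,\cdot)$ is positive definite on $\{x,x'\}^\perp$.
\item[(3)] A diamond is determined by its star at one point.
\end{itemize}
\end{lemma}
\begin{proof}
We have $dB(0)(v)=-2\langle v,\sigma x\rangle/\beta(x)$. This vanishes for all $v$ exactly when $x'=-\sigma x/\beta(x)$. Then $\{x,x'\}^\perp=\{x_+,x_-\}^\perp$ is the sum of a positive definite subspace of $V_+$ and a negative definite subspace of $V_-$. Substituting (\ref{affinechart}) into $\beta$ gives (2). For null $v$ we get $B(tv)=1-t^2q(v,\sigma v)$, which gives (1).

Suppose two diamonds have the same star at $x$. Use the affine chart in which (2) applies to the first. The star is symmetric under $v\mapsto-v$, so $dB(0)=0$ for the second as well. The two forms $q(v,\sigma v)$ agree on null vectors, so they differ by a multiple of $\langle v,v\rangle$. Relative to $\langle\cdot,\cdot\rangle$ each has exactly two eigenvalues, and these are opposite. So the multiple is zero. Hence the two functions $B$ are equal, and so are the diamonds.
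\end{proof}

\begin{theorem}\label{quadricthm}
Every uniform domain in the quadric $X$ is a diamond.
\end{theorem}
\begin{proof}
We may assume the identity is a chart for $\Omega$. Let $\widetilde U\subset\widetilde\Omega$ be the cones over $U$ and $\Omega$ on which $o^*>0$, and let $C$ be the closed convex cone generated by $\widetilde\Omega$. Scale each $\xi\in W$ so that $\xi(o)=1$, and let $C'$ be the cone on which all of these are non-negative. Since $W$ spans $V^*$, the cone $C'$ contains no line.

Multiply each chart $g$ by $\pm1$ so that $go\in\widetilde\Omega$. Since $U$, $W$ and $\Omega$ are connected,
$$g\widetilde U\subset\widetilde\Omega\qquad\text{and}\qquad g^{-1}C\subset C'.$$
In particular $C$ contains no line. In (\ref{affinechart}) the quantity $\langle v,v\rangle$ takes both signs near $v=0$, so the convex hull of $\widetilde U$ is a neighborhood of $o$. Hence $\widetilde\Omega\subset\interior C$. As in the proof of (\ref{weights}), if points of $\Omega$ converge to a point outside $\Omega$, then the norms of their charts tend to infinity.

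\smallskip
{\bf Claim 1.} {\em If $y$ spans an extreme ray of $C$ then $\langle y,\cdot\rangle$ has no zero on $\Omega$.}

The vector $y$ lies in the closure of $\widetilde\Omega$. Choose charts $g_i$ at points converging to $[y]$, such that $g_i/\|g_i\|$ converges to some $T\ne0$. By (\ref{harnack}) we have $To\ne0$, so $To$ is a positive multiple of $y$. The map $T$ sends the convex hull of $\widetilde U$, which is a neighborhood of $o$, into $C$. Since $y$ is extreme, the image of $T$ is $\RR y$.

The map $g_i$ preserves the form, so $\|g_i^{-1}\|=\|g_i\|$ and $o^*\circ g_i^{-1}=\langle g_io',\cdot\rangle$. The second inequality in (\ref{harnack}), applied to $g_i^{-1}$, now gives $To'\ne0$. Hence $[y]=[To']$ is the limit of the points $[g_io']$, which lie in the closed set $\Omega^*$. This proves the claim.

\smallskip
Let $\Lambda_+$ be the set of vectors $y$ on extreme rays for which $\langle y,\cdot\rangle$ is negative on $\widetilde\Omega$, and let $\Lambda_-$ be the set for which it is positive. Let $V_\pm$ be the span of $\Lambda_\pm$, and $C_\pm$ the convex cone generated by $\Lambda_\pm$.

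\smallskip
{\bf Claim 2.} {\em $V=V_+\oplus V_-$ is an orthogonal splitting and $C=C_+\oplus C_-$. Both summands are non-zero. Vectors in $\interior C_+$ are negative and vectors in $\interior C_-$ are positive.}

If $y\in\Lambda_+$ and $y'\in\Lambda_-$ then both lie in $C$. So $\langle y,y'\rangle$ is both non-positive and non-negative, and $V_+\perp V_-$. The cone $C$ is generated by its extreme rays and has interior, so $V_++V_-=V$. The form is non-degenerate, so the sum is direct.

For $y\in\Lambda_+$ the functional $\langle y,\cdot\rangle$ is non-positive on $C_+$ and not identically zero there. Hence it is negative on $\interior C_+$. Each vector of $\interior C_+$ is a sum of such $y$, so it is negative. The case of $C_-$ is similar. Finally $\interior C$ contains null vectors, so neither summand is zero. This proves the claim.

\smallskip
{\bf Claim 3.} {\em Suppose $y\ne0$ and $[y]\notin\Omega$, and there is $u\in\widetilde\Omega$ with $y+tu\in\widetilde\Omega$ for all $t>0$. Then $y_+$ is null.}

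Write $y+tu=s_tg_to$ where $g_t$ is a chart and $s_t>0$. As $t\to0$ we have $\|g_t\|\to\infty$, so $s_t\to0$ by (\ref{harnack}). The vectors $y_+$ and $y_-+tu$ lie in $C$. Their images under $g_t^{-1}$ therefore lie in $C'$, and they sum to $s_to$. Since $C'$ is closed and contains no line, $g_t^{-1}y_+\to0$. But $\langle y_+,y_+\rangle=\langle g_t^{-1}y_+,g_t^{-1}y_+\rangle$, which proves the claim.

\smallskip
Set $D=X\cap\PP(\interior C)$. By Claim 2 this is homeomorphic to the product $\PP(\interior C_+)\times\PP(\interior C_-)$, so it is a domain containing $\Omega$. By Claims 2 and 3, a photon segment in $D$ that starts in $\Omega$ cannot leave $\Omega$. Hence $\Omega=D$.

It remains to identify $C_\pm$. Suppose some $w\in\partial C_+$ is not null, and scale it so that $\langle w,w\rangle=-1$. Choose $w'\in\interior C_-$ with $\langle w',w'\rangle=1$. There is a null vector $y_0\in\Lambda_+$ with $\langle y_0,w\rangle<0$. Approaching the ray of $y_0$ shows that $-\langle u_+,w\rangle$ is unbounded above on the connected set of $u_+\in\interior C_+$ with $\langle u_+,u_+\rangle=-1$. In the same way $\langle u_-,w'\rangle$ is unbounded above on the set of $u_-\in\interior C_-$ with $\langle u_-,u_-\rangle=1$. So we can choose $u_\pm$ to make these two numbers equal.

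Then $u=u_++u_-$ and $y=w+w'$ are null and orthogonal. For $t>0$ the null vector $y+tu$ lies in $\interior C$, hence in $\widetilde\Omega$. Also $[y]\notin\Omega$. By Claim 3 the vector $w$ is null, a contradiction.

Thus $\interior C_+$ is a component of the set of negative vectors in $V_+$. It does not contain a pair of opposite vectors, so $V_+$ has exactly one negative direction. By symmetry $V_-$ has exactly one positive direction and $\interior C_-$ is a component of its positive vectors. Hence $\Omega$ is a diamond.
\end{proof}

\section{Nagano Spaces of Real Type}\label{nagano}

For the rest of the paper, until the proofs at the end of section \ref{patching} and again in section \ref{hessians}, $X$ is a Nagano space of real type other than a projective space. The facts in this section are standard, see \cite{KN,Na,Ta} and \cite{LM}.

The coefficient of $\alpha$ gives a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$, and $P=G_0\exp\g_1$ where $G_0$ has Lie algebra $\g_0$. Set $E=\g_{-1}$ and identify it with an affine chart by $v\mapsto\exp(v)o$. Then $G_0$ acts linearly on $E$. Let $\Cone\subset E$ be the $G_0$--orbit of the non-zero vectors in the root space $\g_{-\alpha}$. Here is the list of these spaces.

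\begin{center}\small
\begin{tabular}{lllll}
$\g$ & $E$ & $\Cone$ & $J$ & standard domain\\ \hline
$\mathfrak{sl}(p+q,\RR)$, $p,q\ge2$ & $p\times q$ matrices & rank $1$ & $A_3$ & positive $p$--planes\\
$\mathfrak{so}(a+1,b+1)$ & $\RR^{a,b}$ & null & all & diamond\\
$\mathfrak{sp}(2r,\RR)$, $\mathfrak{su}(r,r)$, & Hermitian matrices & rank $1$ & $C_2$ & positive definite\\
\quad $\mathfrak{so}^*(4r)$, $\mathfrak e_{7(-25)}$ & \quad over $\RR,\CC,\HH,\mathbb O$ & & & \quad matrices\\
$\mathfrak{so}(n,n)$, $n\ge5$ & skew matrices & rank $2$ & $D_4$ & $\SO(n,\CC)/\SO(n)$\\
$\mathfrak e_{6(6)}$ & $\RR^{16}$ & pure spinors & $D_5$ & $\Sp(2,2)/\Sp(2)^2$\\
$\mathfrak e_{7(7)}$ & split Albert algebra & rank $1$ & $D_6$ & $\SL(4,\HH)/\Sp(4)$
\end{tabular}
\end{center}

In each row $J$ is the connected subdiagram of the stated type in which $\alpha$ is the node of the standard representation of an orthogonal group. In $A_3$ this is the middle node. Slices of type $J$ are quadric slices, and from now on {\em slice} means one of these.

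A {\em photon} is a translate of the projective line $X_{\{\alpha\}}$. Stars are defined as before. A {\em quadric subspace} of $E$ is a $G_0$--translate $S$ of $E\cap X_J$. It is a linear subspace carrying an indefinite form $q_S$, defined up to scale.

\begin{itemize}
\item[(N1)] The photons through $x\in E$ are the closures of the lines $x+\RR v$ with $v\in\Cone$, and $\exp(x+tv)o$ is an affine function of $t$. The slices through $x$ are the closures of the sets $x+S$, and on these our affine chart is one of the form (\ref{affinechart}). The null vectors of $q_S$ are the vectors in $S\cap\Cone$.
\item[(N2)] Any two vectors in $\Cone$ lie in a common quadric subspace. Hence two photons that meet lie in a common slice.
\item[(N3)] The cone $\Cone$ spans $E$, and $\PP(\Cone)$ is a closed connected manifold. The stabilizer of $\Cone$ in $\GL(E)$ is a real algebraic group with Lie algebra $\ad\g_0$.
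\end{itemize}

For matrices, (N2) says that two members of $\Cone$ are supported in a $2\times2$ block, or a $4\times4$ block in the skew case, after a change of basis. Over $\mathbb O$ it says that two points of the projective plane lie on a line. In the last two rows, the Bruhat decomposition of $G_0$ moves the two vectors into root spaces. The Weyl group of $G_0$ has two orbits on pairs of distinct roots of $E$, with angles $\pi/3$ and $\pi/2$, and both angles occur in $E\cap X_J$. The last assertion of (N3) follows from Demazure's computation \cite{De} of the automorphism groups of flag varieties.

Since $\Cone$ spans $E$, any two points of a domain are again joined by a chain of photon segments in the domain.

Define an inner product $(v,w)$ on $E$ as a negative multiple of the Killing form evaluated on $v$ and $\theta w$. Choose the multiple so that, for unit $v\in\Cone$, the element $\exp t(v-\theta v)$ moves $0$ to $\tanh(t)\,v$. The {\em standard domain} $\Ball$ is the orbit of $0$ under the connected group whose Lie algebra is spanned by $\g_0^\theta$ and the elements $v-\theta v$ with $v\in E$. By \cite{Na} it is a bounded domain in $E$, and a Riemannian symmetric space for this group. Point stabilizers are compact, so the fixed points $\pm v$ of the flow above are not in $\Ball$. With (\ref{qhuniform}) this gives:

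\begin{itemize}
\item[(N4)] $\Ball$ is uniform, and its star at $0$ is $\{0\}\cup\{v\in\Cone:(v,v)<1\}$.
\end{itemize}

\section{Patching Convexity Functions}\label{patching}

Suppose $\Omega\subset X$ is uniform and contains $0\in E$. By (\ref{inherit}) and (\ref{quadricthm}), every component $D$ of the intersection of $\Omega$ with a slice is a diamond. It has a quadratic form $\beta$, and we write $B_D(y)=\beta(\exp(y)o)$ for $y$ in the part of the slice that lies in $E$. This is a polynomial, and it is positive on $D$.

Suppose $x\in\Omega\cap E$ and $v\in\Cone$. The component through $x$ of the intersection of $\Omega$ with the corresponding photon is an interval with two endpoints. Let $b_{x,v}(t)$ be the polynomial of degree at most two, with $b_{x,v}(0)=1$, whose roots are the parameters of these endpoints on the line $x+tv$. An endpoint at infinity lowers the degree. By (\ref{diamond})(1) and (N1),
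\begin{equation}\label{overlap}
B_D(x+tv)=B_D(x)\,b_{x,v}(t)
\end{equation}
whenever $x\in D$ and $v$ is tangent to $D$. The function $b_{x,v}$ does not depend on $D$. In other words, the convexity functions of two slices differ by a constant along a common photon.

\begin{proposition}[patching]\label{patch}
There is a polynomial $B$ on $E$ with the following property. If $S$ is a quadric subspace and $D$ is the diamond through $0$ in its slice, then $B|S=B_D/B_D(0)$.
\end{proposition}
\begin{proof}
Choose a basis $e_1,\dots,e_n$ of $E$ in $\Cone$, and an open coordinate box $A\subset\Omega$ centered at $0$. To a segment in $A$ from $x$ to $x+te_i$ assign the number $\log b_{x,e_i}(t)$. By (N2) each coordinate rectangle in $A$ lies in a single diamond $D$. There, by (\ref{overlap}), these numbers are the increments of $\log B_D$. So they are additive along coordinate lines and sum to zero around coordinate rectangles. Hence there is a positive function $B$ on $A$ with $B(0)=1$ and
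$$B(x+te_i)=B(x)\,b_{x,e_i}(t).$$
This function is a polynomial of degree at most two in each variable separately. By Lagrange interpolation it is a polynomial.

Now suppose $v\in\Cone$ is arbitrary, and for $x\in A$ set
$$\psi(x)=b_{x,v}'(0)-\partial_v\log B(x).$$
Fix $x$ and $i$. By (N2) there is a diamond $D$ through $x$ that is tangent to both $v$ and $e_i$. On $D$ near $x$ we have
$$\psi=\partial_v(\log B_D-\log B)\qquad\text{and}\qquad\partial_{e_i}(\log B_D-\log B)=0.$$
Hence $\partial_{e_i}\psi(x)=0$. Thus $\psi$ is a constant $\mu$. Integrating along $tv$ gives $b_{0,v}(t)=e^{\mu t}B(tv)$ for small $t$. Both $b_{0,v}(t)$ and $B(tv)$ are polynomials, so $\mu=0$.

Finally, on $S\cap A$ the derivative of $\log B_D-\log B$ now vanishes in every null direction. These directions span $S$, so this function is constant.
\end{proof}

On the tautological bundle near $o$, the formula
$$c(s\exp(v)o)=-\log s-\tfrac12\log B(v)$$
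defines a flow function in the sense of \cite[\S2]{CLT}. Over each of these diamonds it is the characteristic convexity function, up to a constant. Its Hessian has the following property.

\begin{definition}\label{adapted}
A symmetric bilinear form $R$ on $E$ is {\em adapted} if, for each quadric subspace $S$, the restriction $R|S$ is positive definite and equals $q(\cdot,\sigma\,\cdot)$, where $q$ is a multiple of $q_S$ and $\sigma$ is a $q$--orthogonal involution of $S$.
\end{definition}

\begin{theorem}[Main Theorem]\label{uniformmain}
Suppose $X$ is a Nagano space of real type other than a projective space. Then every uniform domain in $X$ is a $G$--translate of $\Ball$.
\end{theorem}
\begin{proof}
We may assume $0\in\Omega$. The first step is to arrange that $dB(0)=0$. Identify $\g_1$ with $E^*$ by $[\phi,v]o=\phi(v)o$. For $v\in\Cone$ the element $\exp\phi$ sends $tv$ to $tv/(1+t\phi(v))$, so it adds $\phi(v)$ to $1/t$. If $t_\pm$ are the roots of $b_{0,v}$ then
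$$dB(0)(v)=b_{0,v}'(0)=-(1/t_++1/t_-).$$
Replace $\Omega$ by its image under $\exp\phi$ with $\phi=\frac12dB(0)$. Then $b'_{0,v}(0)=0$ for all $v\in\Cone$. Applying (\ref{patch}) to the new domain gives a new $B$ with $dB(0)=0$.

Let $R$ be the Hessian of $-\frac12\log B$ at $0$. By (\ref{patch}) and (\ref{diamond})(2) the form $R$ is adapted, and $b_{0,v}(t)=1-t^2R(v,v)$ for $v\in\Cone$. By (\ref{hessian}) there is $g\in G_0$ with $R(v,w)=(gv,gw)$. Replace $\Omega$ by $g\Omega$. Then by (N4) the domains $\Omega$ and $\Ball$ have the same star at $0$.

Let $A$ be the set of points of $\Omega\cap\Ball$ at which the two domains have the same star. Suppose $x\in A$, and $y$ lies in this star on a photon $\ell$ through $x$. Let $\ell'$ be any photon through $y$. By (N2) some slice $Y$ contains $\ell$ and $\ell'$. The components of $\Omega\cap Y$ and $\Ball\cap Y$ through $x$ are diamonds with the same star at $x$. By (\ref{diamond})(3) they are equal. They contain $y$, so $\Omega$ and $\Ball$ determine the same interval around $y$ on $\ell'$. Thus $y\in A$.

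Every point of $\Omega$ is joined to $0$ by a chain of photon segments in $\Omega$, so $\Omega=A$. For the same reason $\Ball=A$.
\end{proof}

\begin{proof}[Proof of (\ref{main}), (\ref{grass}) and (\ref{split})]
By (\ref{qhuniform}) the domain is uniform. If $X$ is a Nagano space for $G$, apply (\ref{uniformmain}). This proves (\ref{grass}).

Otherwise $X$ is one of the four exceptions in (\ref{obstruction}). By the classification of real forms, in these cases $\alpha$ has multiplicity one only for the split groups of types $B_n$ and $C_n$. The case $(C_n,\alpha_1)$ is $\RR P^{2n-1}$, which is excluded. In the case $(B_n,\alpha_n)$ the spin representation of $\Spin(n+1,n)$ is the restriction of a half-spin representation of $\Spin(n+1,n+1)$, and the two groups have the same orbits $X$ and $X^*$. For the larger group $X$ is a Nagano space of real type, and $\Omega$ is still uniform. So (\ref{uniformmain}) applies again. This proves (\ref{main}).

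If $G$ is split then $P$ is maximal by \cite{Z}, and $X$ has real type. This proves (\ref{split}).
\end{proof}

\begin{proof}[Proof of (\ref{closed})]
The holonomy acts cocompactly on the image $\Omega$ of the developing map, so $\Omega$ is a standard domain by (\ref{main}). The stabilizer of a proper domain acts properly on it \cite{Z}, and so preserves a Riemannian metric. This metric pulls back to $M$, where it is complete. Hence the developing map is a covering of $\Omega$, which is contractible.
\end{proof}

\section{Adapted Hessians}\label{hessians}

It remains to show that an adapted form is standard. A functional $\phi\in E^*$ has {\em rank one} if $\phi=(w,\cdot)$ for some $w\in\Cone$. The action of $G_0$ on $E$ is closed under transposition, so this property is $G_0$--invariant. The restriction of $\phi$ to a quadric subspace $S$ is {\em null} if it equals $q_S(u,\cdot)$ with $q_S(u,u)=0$.

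For matrices, the next result is the familiar fact that a matrix has rank one if it has a non-zero entry and all the $2\times2$ minors through that entry vanish.

\begin{lemma}\label{rankone}
Suppose $v\in\Cone$ and $\phi(v)\ne0$, and $\phi|S$ is null for every quadric subspace $S$ that contains $v$. Then $\phi$ has rank one.
\end{lemma}
\begin{proof}
We may assume $v$ spans $\g_{-\alpha}$. Grade $\g$ by the eigenvalues of $-\alpha^\vee$. Since $\alpha$ is long, this gives an orthogonal splitting $E=E_2\oplus E_1\oplus E_0$ with $E_2=\RR v$, and $\g_0$ has degrees $-1$, $0$ and $1$. Let $\mathfrak u$ be the part of $\g_0$ of degree $1$.

The bracket $\mathfrak u\times E_1\to E_2$ is a perfect pairing. Indeed, if $\delta$ is a root of $E_1$ then $-\alpha-\delta$ is a root of $\mathfrak u$, and conversely, and the Killing form pairs opposite root spaces. For $Y\in\mathfrak u$ and $w\in E_1$ we have $\phi(e^Yw)=\phi(w)+\phi([Y,w])$. The element $e^Y$ fixes $v$. So after composing $\phi$ with a suitable $e^Y$ we may assume $\phi|E_1=0$.

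The space $E_0$ is spanned by vectors in $\Cone$. For matrices it is the block complementary to $v$, and in the last two rows of the table it is a sum of long root spaces. Suppose $w\in\Cone\cap E_0$, and let $S$ be a quadric subspace containing $v$ and $w$. The tangent spaces to $\Cone$ at $v$ and $w$ satisfy
$$[\g_0,v]\subset E_2\oplus E_1\qquad\text{and}\qquad[\g_0,w]\subset E_1\oplus E_0.$$
They contain the $q_S$--orthogonals of $v$ and $w$ in $S$, since these are the tangent spaces to the null cone. It follows that $q_S(v,w)\ne0$, and that the $q_S$--orthogonal of $\{v,w\}$ lies in $E_1$, where $\phi$ vanishes. Since $\phi|S$ is null, $\phi(v)\phi(w)=0$. Hence $\phi(w)=0$.

Thus $\phi$ vanishes on $E_1\oplus E_0$, so it is a non-zero multiple of $(v,\cdot)$.
\end{proof}

\begin{proposition}\label{hessian}
If $R$ is adapted then there is $g\in G_0$ with $R(v,w)=(gv,gw)$ for all $v,w\in E$.
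\end{proposition}
\begin{proof}
Write $R(v,w)=(Tv,w)$ with $T$ symmetric. Suppose $v\in\Cone$ and $S$ is a quadric subspace containing $v$. The restriction of $R(v,\cdot)$ to $S$ is $q(\sigma v,\cdot)$, which is null. Also $R(v,v)>0$. By (\ref{rankone}) we have $Tv\in\Cone$.

Any two vectors of $\Cone$ lie in a subspace on which $R$ is positive definite, by (N2). Hence $T$ induces a continuous injection of $\PP(\Cone)$ into itself. This is a closed connected manifold, so the map is onto. Since $\Cone$ spans $E$, it follows that $T$ is invertible and $T\Cone=\Cone$.

A real algebraic group that contains a positive definite symmetric matrix contains all its real powers. So by (N3) the map $(T^2)^{1/4}$ is given by an element $g\in G_0$. The form $R_1(v,w)=R(g^{-1}v,g^{-1}w)$ is adapted. It equals $(T_1v,w)$, where $T_1=g^{-2}T$ is an orthogonal involution that preserves $\Cone$.

For $v\in\Cone$ set $u=v-T_1v$. By (N2) the vector $u$ lies in a quadric subspace, so $R_1(u,u)\ge0$. But $T_1u=-u$, so $R_1(u,u)=-(u,u)$. Hence $u=0$. Since $\Cone$ spans $E$, the map $T_1$ is the identity.
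\end{proof}

\end{document}
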